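\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.3cm]{geometry}
\usepackage[shortlabels]{enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{hyp}[thm]{Hypothesis}
\newtheorem{prop}[thm]{Proposition}

\newcommand\cP{\mathcal P}
\newcommand\cL{\mathcal L}
\newcommand\cQ{\mathcal Q}
\newcommand\cO{\mathcal O}
\newcommand\bG{\mathbf G}
\newcommand\bS{\mathbf S}
\newcommand\bM{\mathbf M}
\newcommand\herm{\mathrm H}
\newcommand\PSU{\mathrm{PSU}}
\newcommand\PSL{\mathrm{PSL}}
\newcommand\PSp{\mathrm{PSp}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\soc}{soc}
\DeclareMathOperator{\tr}{tr}
\renewcommand\le{\leqslant}
\renewcommand\ge{\geqslant}

\title[Transitive generalized quadrangles]{A characterization of the Hermitian generalized quadrangles by transitivity}
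\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for all sufficiently large $t$, a generalized quadrangle of order $(t^2,t)$ whose automorphism group is transitive on points is the Hermitian quadrangle $\herm(3,t^2)$. We also prove that if $s$ and $t$ are distinct powers of a common integer, then, with finitely many exceptions, a generalized quadrangle of order $(s,t)$ whose automorphism group is transitive on points and on lines is $\herm(3,q^2)$, $\herm(4,q^2)$ or the dual of one of these. Neither primitivity nor any local symmetry is assumed.
\end{abstract}

\maketitle

\section{Introduction}

We show that the large Hermitian quadrangles can be recognized from the shape of their parameters and the mere transitivity of a group of automorphisms.

\begin{thm}\label{main}
There is an absolute constant $s_0$ with the following property. Let $\cQ$ be a finite thick generalized quadrangle of order $(s,t)$, where $s>t$ and $s\ge s_0$, and let $G\le\Aut(\cQ)$ be transitive on points. Suppose that either
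\begin{enumerate}[(a)]
\item $s=t^2$, or
\item $s$ and $t$ are powers of a common integer and $G$ is also transitive on lines.
\end{enumerate}
Then, for some prime power $q$, either $\cQ\cong\herm(3,q^2)$ and $\soc(G)=\PSU_4(q)$, or $\cQ$ is the dual of $\herm(4,q^2)$ and $\soc(G)=\PSU_5(q)$.
\end{thm}

Earlier characterizations of the classical quadrangles ask much more of the group. Fong and Seitz \cite{FS} assumed the Moufang condition, and Buekenhout and Van Maldeghem \cite{BVM} assumed distance-transitivity. Bamberg, Li and Swartz treated antiflag-transitive groups \cite{BLS1} and then locally $2$-transitive groups \cite{BLS2}. Building on \cite{BGMRS}, Burness, Feng and Lu \cite{BFL} recently showed that $\cQ$ is classical if $G$ is flag-transitive and primitive on both points and lines. These theorems are cases of the conjecture of Kantor \cite{K} that, up to duality, there are just two non-classical finite flag-transitive quadrangles. They hold for all orders, which Theorem \ref{main} does not. However, their hypotheses force the stabilizers to be large, whereas in Theorem \ref{main} a stabilizer is an arbitrary subgroup and may even be trivial.

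Up to duality, every known quadrangle with $s\ne t$ has order $(q^2,q)$, $(q^3,q^2)$ or $(q+1,q-1)$. The first of these orders carries many non-classical examples, among them the flock quadrangles. The closest precedent for part (a) is the theorem of Yoshiara \cite{Y} that no group acts regularly on the points of a quadrangle of order $(t^2,t)$. Swartz \cite{Sw} obtained restrictions on point-regular groups for the order $(u^2,u^3)$. Theorem \ref{main} has the following immediate consequences.

\begin{cor}
With finitely many exceptions, the following statements hold.
\begin{enumerate}[(i)]
\item A line-transitive generalized quadrangle of order $(s,s^2)$ is the elliptic quadric $\mathrm Q^-(5,s)$.
\item Kantor's conjecture holds for quadrangles whose parameters are distinct powers of a common integer.
\end{enumerate}
\end{cor}

We do not settle Kantor's conjecture for other orders, and we have not computed $s_0$. The proof uses the Classification of Finite Simple Groups and has four steps.
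\begin{itemize}
\item We compute Benson's character on suitable elements whose order is divisible by a prime not dividing $s+t$ (Lemma \ref{brauer}).
\item We deduce that $G$ is almost simple of Lie type and bounded rank (Theorem \ref{reduction}).
\item We show that the primes dividing a given cyclotomic factor of $|\soc(G)|$ behave alike, whatever the stabilizer may be (Propositions \ref{nomix} and \ref{exponent}). This takes the place of a case analysis of subgroups.
\item It follows that $s+1$ and $st+1$ are essentially values of products of cyclotomic polynomials. This forces $s$ and $t$ to be powers of the characteristic (Proposition \ref{power}), and $\cQ$ is then easily identified.
\end{itemize}

\section{Finite generalized quadrangles}

Let $\cQ=(\cP,\cL)$ be a finite thick generalized quadrangle of order $(s,t)$, and put $v=|\cP|$ and $b=|\cL|$. We write $P\sim P'$ if $P$ and $P'$ are distinct collinear points. For a positive integer $m$ and a set $\tau$ of primes, $m_\tau$ is the $\tau$-part of $m$. For a finite abelian group $S$, $S_\tau$ is its Hall $\tau$-subgroup.

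\begin{lem}[{\cite[1.2.1--1.2.3, 1.4.1, 2.2.1]{PT}}]\label{basics}\leavevmode
\begin{enumerate}[(i)]
\item $v=(s+1)(st+1)$ and $b=(t+1)(st+1)$.
\item $s+t$ divides $st(s+1)(t+1)$, and $s\le t^2$ and $t\le s^2$.
\item If $\cQ$ contains an $(i+1)\times(j+1)$ grid with $i,j\ge1$, then $ij\le t^2$.
\item A subquadrangle of order $(s',t')$ has $s'=s$ or $s't'\le s$. Dually, $t'=t$ or $s't'\le t$.
\end{enumerate}
\end{lem}

\begin{lem}\label{orders}
If $s>t$ are powers of a common integer, then $(s,t)=(u^{a+1},u^a)$ for some integers $u\ge2$ and $a\ge1$.
\end{lem}

\begin{proof}
Write $s=u^{a+k}$ and $t=u^a$ with $\gcd(a,k)=1$. By Lemma \ref{basics}(ii), $u^k+1$ divides $st+1=u^{2a+k}+1$. Hence $2a+k$ is an odd multiple of $k$, so $k$ divides $a$ and $k=1$.
\end{proof}

\begin{lem}\label{hemi}
If $s=t^2$ and $G\le \Aut(\cQ)$ is transitive on $\cP$, then $G$ is transitive on $\cL$ or has two orbits of length $b/2$.
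\end{lem}

\begin{proof}
Every point lies on the same number $m$ of lines of a given orbit. By Cameron, Goethals and Seidel \cite{CGS} and Thas \cite{T}, a nonempty set of lines with this property in a quadrangle of order $(t^2,t)$ has $m=t+1$ or $m=(t+1)/2$.
\end{proof}

\section{Automorphisms and their characters}

\subsection{Fixed substructures}

Let $\cQ_g=(\cP_g,\cL_g)$ consist of the points and lines fixed by an automorphism $g$. By \cite[2.3.1, 2.4.1]{PT}, the fixed substructure of an automorphism, or of a group of automorphisms, is one of the following:
\begin{enumerate}[(1)]
\item a possibly empty set of pairwise non-collinear points, or the dual;
\item a set of lines on one point, together with some points on these lines, or the dual;
\item a grid or a dual grid;
\item a thick subquadrangle.
\end{enumerate}
Bounds like those in the next lemma appear in \cite{BPP}.

\begin{lem}\label{fix}
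Let $s\ge t$ and $1\ne g\in\Aut(\cQ)$.
\begin{enumerate}[(i)]
\item $|\cP_g|\le 3st$ and $|\cL_g|\le3st$.
\item If $g$ fixes a flag, then $|\cP_g||\cL_g|\le2(s+1)^3$.
\item $|\Aut(\cQ)|\le s^{O(\log\log s)}$ as $s\to\infty$.
\end{enumerate}
\end{lem}

\begin{proof}
A set of type (1) has at most $st+1$ elements, and a grid has at most $t^2+2s+1$ points. A proper thick subquadrangle has $s't'\le s$ and $s'\le t$, by Lemma \ref{basics}(ii) and (iv). Parts (i) and (ii) now follow by counting in each type.

For (iii), take an ordinary quadrangle, a third point on one of its lines and a third line on one of its points. The stabilizer of these ten elements fixes a thick subquadrangle elementwise. Each time we fix a further point outside it, we obtain a larger one, and by Lemma \ref{basics} the product of the parameters is raised to at least the power $3/2$. So there is a base of size $O(\log\log s)$.
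\end{proof}

\subsection{Benson's character}

Let $A$ be the product of the point-line incidence matrix with its transpose. Its eigenvalues are $(s+1)(t+1)$, $s+t$ and $0$, and the first is simple. The kernel of $A$ has dimension $s^2(st+1)/(s+t)$. The corresponding matrix on lines has the same nonzero eigenvalues. Let $\chi$ be the integer-valued character of $\Aut(\cQ)$ on the eigenspace for $s+t$. Let $w(g)$ be the number of flags $(P,\ell)$ such that $P^g$ lies on $\ell$. As observed by Benson \cite{Ben},
\begin{equation}\label{benson}
w(g)=\tr(gA)=(s+1)(t+1)+(s+t)\chi(g).
\end{equation}
If $g$ fixes no point, then $w(g)$ is the number of points $P$ with $P\sim P^g$. The eigenvalues of $A$ also show that every set $\cO$ of points satisfies
\begin{equation}\label{mixing}
\sum_{\ell\in\cL}\Bigl(|\ell\cap\cO|-\frac{|\cO|}{v}(s+1)\Bigr)^2\le(s+t)|\cO|.
\end{equation}

\begin{lem}\label{two}
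Let $g\in\Aut(\cQ)$.
\begin{enumerate}[(i)]
\item If $P\sim P^g$ and $g$ does not fix the line $\ell$ joining them, then $P$ and $P^g$ are the only points $P'$ of $\ell$ with $P'\sim P'^g$.
\item If $g$ fixes no point and no line, then $w(g)\le(st+1)(2+\sqrt{s+t})$.
\end{enumerate}
\end{lem}

\begin{proof}
If $P'$ is a third point of $\ell$, then $P'^g$ is not on $\ell$, and its unique neighbour on $\ell$ is $P^g$. This proves (i). In (ii), the set $\cO=\{P:P\sim P^g\}$ has $w(g)$ points, and $w(g)$ distinct lines meet it in exactly two points. Now apply \eqref{mixing}.
\end{proof}

The next lemma is an application of the Brauer construction for permutation modules, due to Scott \cite{Sc} and Brou\'e \cite{Br}. For point-regular groups, related character-theoretic restrictions were found by Ott and by Nelson and Swartz; see \cite{NS}.

\begin{lem}\label{brauer}
Let $r$ be a prime not dividing $s+t$. Let $g=g_1g_2\in\Aut(\cQ)$, where $g_1$ is the $r$-part of $g$.
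\begin{enumerate}[(i)]
\item Suppose that $g_1$ fixes no point. If $r$ divides $(s+1)(t+1)$, then $\chi(g)=0$ and $w(g)=(s+1)(t+1)$. Otherwise $\chi(g)=-1$ and $w(g)=st+1$.
\item If $\cQ_{g_1}$ is a thick subquadrangle, with character $\chi'$, then $\chi(g)=\chi'(g_2)$.
\end{enumerate}
\end{lem}

\begin{proof}
The $r$-adic limit $E=\lim A^{k!}$ is an idempotent matrix over $\mathbb Z_r$. Its image affords $\chi$ if $r$ divides $(s+1)(t+1)$, and $1+\chi$ otherwise. Adjoin the eigenvalues of $g_2$ to $\mathbb Z_r$, and let $E_\lambda$ be the product of $E$ with the projection onto the $\lambda$-eigenspace of $g_2$. The image of $E_\lambda$ is a direct summand of a permutation module for the $r$-group $\langle g_1\rangle$, so it is itself a permutation module. The trace of $g_1$ on it is therefore the dimension of its Brauer quotient \cite{Br}. This is the rank modulo $r$ of the principal submatrix of $E_\lambda$ on $\cP_{g_1}$. In case (i) we obtain $\tr(gE)=0$, as required.

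Taking this submatrix modulo $r$ is a ring homomorphism on the matrices commuting with $g_1$. In case (ii) the parameters of $\cQ_{g_1}$ are congruent to $s$ and $t$ modulo $r$. So the homomorphism sends $A$ and $E_\lambda$ to the reductions of their analogues $A'$ and $E'_\lambda$ for $\cQ_{g_1}$. Reduction preserves the rank of an idempotent, and hence $\tr(gE)=\tr(g_2E')$.
\end{proof}

\begin{lem}\label{smallsub}
Let $s\ge t\ge8$, and let $g\in\Aut(\cQ)$ have prime order not dividing $s+t$. If $\cQ_g$ is a thick subquadrangle of order $(s',t')$ with $v'$ points, then
\[
v'=O(\min\{s,t^{5/3}\})\quad\text{and}\quad s't'=O(s^{1/2}t^{1/6}).
\]
\end{lem}

\begin{proof}
By Lemma \ref{brauer}(ii), $\chi(g)=\chi'(1)$. The subquadrangle has $v'=1+\chi(g)+d$ points, $b'=1+\chi(g)+d^*$ lines and $v'+b'-1+(s't')^2$ flags, where
\[
d=\frac{s'^2(s't'+1)}{s'+t'},\qquad d^*=\frac{t'^2(s't'+1)}{s'+t'}.
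\]
Every flag with a fixed point or a fixed line is counted by $w(g)$, so $w(g)\ge tv'+sb'+1-(s't')^2$. By \eqref{benson}, $td+sd^*\le st+(s't')^2$. Since $t'd+s'd^*>(s't')^2$, we get
\[
(t-t')d+(s-s')d^*\le st.
\]
Now $s'\le s/2$, so $d^*\le2t$. Then $t'^2\le2t$, so $t'\le t/2$ and $d\le2s$. If $s'\le t'$, this gives $s't'^2\le4t$. If $s'\ge t'$, it gives $s'^2t'\le4s$ and $t'^3\le4t$. As $s'\le t'^2$, the bounds follow in both cases.
\end{proof}

\section{A reduction to groups of Lie type}

By Lemmas \ref{orders} and \ref{hemi}, if Theorem \ref{main} is false then there is a sequence of counterexamples satisfying the following hypothesis, which we assume from now on.

\begin{hyp}\label{hyp}
The pair $(\cQ,G)$ runs through an infinite sequence in which $\cQ$ has order $(s,t)=(u^{a+1},u^a)$ and $s\to\infty$. The group $G\le\Aut(\cQ)$ is transitive on $\cP$. Either $G$ is transitive on $\cL$, or $a=1$ and $G$ has two orbits of length $b/2$ on $\cL$.
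\end{hyp}

We pass to infinite subsequences without comment. A quantity is \emph{bounded} if it is $O(1)$, and \emph{negligible} if it is at most $s^{o(1)}$. We write $X\lesssim Y$ if $X/Y$ is negligible, and $X\approx Y$ if also $Y\lesssim X$. A quantity which is not negligible may be assumed to exceed $s^c$ for a constant $c>0$.

Put $\Psi_k(x)=x^k+1$ for even $k$, and $\Psi_k(x)=(x^k+1)/(x+1)$ for odd $k$. Set
\[
n=\frac{st+1}{u+1}=\Psi_{2a+1}(u),\qquad w_1=st+1,\qquad w_2=(s+1)(t+1).
\]
Let $\pi_0$ be the set of primes dividing $u+1$. Let $\pi_1$ and $\pi_2$ be the sets of primes outside $\pi_0$ which divide $st+1$ and $s+1$, respectively. Note that $s+t=t(u+1)$, that $\gcd(s+1,t+1)\le2$, and that $\gcd(w_1,w_2)=u+1$. The $\pi_0$-part of $u^k+1$ divides $2$ if $k$ is even, and divides $k(u+1)$ if $k$ is odd. As $a$ is negligible,
\begin{equation}\label{parts}
v_{\pi_0}\lesssim s^{2/3},\qquad v_{\pi_1}\approx n,\qquad v_{\pi_2}\approx\Psi_{a+1}(u).
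\end{equation}

\begin{lem}\label{pure}
Let $r\in\pi_i$, where $i\in\{1,2\}$.
\begin{enumerate}[(i)]
\item If the $r$-part of $g\in G$ fixes no point, then $w(g)=w_i$.
\item If an $r$-subgroup fixes a point, then its fixed substructure is a thick subquadrangle of order $(s',t')\equiv(s,t)\pmod r$.
\item If $i=1$ and an $r$-subgroup fixes a line, then it fixes a point.
\end{enumerate}
\end{lem}

\begin{proof}
Part (i) is Lemma \ref{brauer}(i). Since $s=ut$ and $r\nmid u+1$, the prime $r$ is odd, $t\not\equiv0,\pm1$ and $s\not\equiv0,1\pmod r$. So a fixed point lies on at least three fixed lines, and a fixed line which has a fixed point has at least three. This gives (ii). Part (iii) holds because $r\nmid s+1$.
\end{proof}

\begin{lem}\label{class}\leavevmode
\begin{enumerate}[(i)]
\item If $1\ne g\in G$, then $w(g)>0$ and $|g^G|\gtrsim s^{1/2}$.
\item A normal subgroup $N$ of $G$ whose orbits on $\cP$ have length $\lambda<s/6$ is semiregular on $\cP$.
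\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{benson}, $w(g)\equiv1\pmod t$. Take the first nonempty set among $\cP_g$, $\cL_g$ and $\{P:P\sim P^g\}$. It is invariant under $C_G(g)$, and by Lemmas \ref{fix} and \ref{two} it has density $O(s^{-1/2})$ in $\cP$ or $\cL$. Every orbit of $C_G(g)$ has density at least $1/(2|g^G|)$, so (i) follows. For (ii), counting orbits gives $v/\lambda\le v/|N|+3st$, which fails if $|N|\ge2\lambda$.
\end{proof}

\begin{lem}\label{abelian}
$G$ has no abelian minimal normal subgroup.
\end{lem}

\begin{proof}
Suppose that $N$ is one, of exponent $r$. Then $r$ divides both $v$ and $b$, so $r\in\pi_0\cup\pi_1$.

\smallskip\noindent\textbf{Case 1: $r\in\pi_1$.}
Suppose first that $N_P\ne1$ for a point $P$, and let $(s',t')$ be the order of its fixed subquadrangle. By Lemma \ref{pure}(iii), every point and line of this subquadrangle has stabilizer exactly $N_P$ in $N$. So its images under $G$ partition $\cP$ and have no lines in common. They contain $v(t'+1)/(s'+1)$ lines in all, and this number is $b$ or $b/2$. Hence $s+1$ divides $(s'+1)(t+1)$, and $s'+1\ge(s+1)/2$. But $s'\le s^{2/3}$ by Lemma \ref{basics}.

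Thus $N$ is semiregular on points and on lines, and $\sum_{1\ne g\in N}w(g)=(|N|-1)(st+1)$. This sum counts the ordered pairs of collinear points in a common $N$-orbit, so it is divisible by $v$. Dually, it is divisible by the length of a $G$-orbit on $\cL$. Hence $|N|>w_2/2$, or $a=1$ and $|N|>w_2/4$. Both are impossible, because $|N|$ divides $n$.

\smallskip\noindent\textbf{Case 2: $r\in\pi_0$.}
Let $\Omega=\cP$ if $a$ is odd, and $\Omega=\cL$ if $a$ is even. Then $G$ is transitive on $\Omega$, and the length $\lambda$ of an $N$-orbit on $\Omega$ divides $2(2a+1)(u+1)$. Suppose that each element of $\Omega$ is collinear, respectively concurrent, with $\delta$ others in its $N$-orbit. Take the trace of $A$, or of its analogue for lines, on the $N$-invariant functions on $\Omega$. Modulo $t$ this gives $(1+\delta)|\Omega|/\lambda\equiv1$, so $t$ divides $\lambda-1-\delta$. If $\lambda=1+\delta$, then $N$ fixes a line or a point, and hence fixes its whole $G$-orbit, contrary to Lemma \ref{fix}. So $\lambda\ge t+1+\delta$, which forces $a=1$.

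By Lemma \ref{class}, $N$ is now semiregular on $\cP$ and $\delta>0$. Hence $\lambda>u+1$ and $r\in\{2,3\}$. An element of order $2$ or $3$ with $P\sim P^g$ fixes the line joining these points. So every $1\ne g\in N$ fixes a line, and $w(g)=(s+1)|\cL_g|$. Thus $r$ divides $u^2+1$. It follows that $r=2$, that $|N|=2(u+1)$, and that $|N_\ell|\le2$ for every line $\ell$. Also $|\cL_g|\equiv1\equiv b\pmod u$.

The $2u+1$ involutions of $N$ therefore form at most two $G$-classes, whose lengths divide $b$. If there are two, then each length $c$ satisfies $|\cL_g|=b/(2c)$, so $2c\equiv1\pmod u$, and the lengths are $(u+1)/2$ and $(3u+1)/2$. For large $u$, neither $2u+1$ nor $(3u+1)/2$ divides $b=(u+1)(u^3+1)$, a contradiction.
\end{proof}

\begin{thm}\label{reduction}
The socle $T$ of $G$ is a simple group of Lie type of bounded rank, over a field whose order is not negligible. The index $|G:T|$ is negligible.
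\end{thm}

\begin{proof}
By Lemma \ref{abelian}, $T=T_1\times\dots\times T_k$ with each $T_i$ nonabelian simple, and $G\le\Aut(T)$. Lemma \ref{fix}(iii) shows that $k$ is negligible. So $|T_i|\gtrsim s^{1/2}$ by Lemma \ref{class}(i), and then $k=O(\log\log s)$. As $|\Out(T_i)|=O(\log|T_i|)$, the index $|G:T|$ is negligible. If $T_i$ is alternating of degree $d$, then a $3$-cycle gives $d^3\gtrsim s^{1/2}$, contrary to Lemma \ref{fix}(iii). So each $T_i$ is of Lie type.

\smallskip\noindent\textbf{Step 1: the ranks are bounded.}
Suppose that $T_i$ is classical of dimension $d\to\infty$, defined over $\mathbb F_q$. A long root element gives $v\le q^{O(d)}$, by Lemma \ref{class}(i). Let $P$ be a point moved by $T_i$, and let $H=(T_i)_P$. Then $q^{d/2}\le|T_i:H|\le v$, so $q$ is negligible.

By the theorems of Aschbacher and Liebeck \cite[Theorems 1.2.1, 5.2.4]{KL}, a proper subgroup of index $q^{O(d)}$ fixes a subspace of bounded dimension or codimension. (Here a symplectic group in characteristic $2$ is regarded as an orthogonal group.) The stabilizer of such a subspace has a classical factor of dimension $d-O(1)$. On passing to this factor, the index of the subgroup induced by $H$ drops by a factor of at least $q^{d/2}$. After boundedly many steps, $H$ covers a naturally embedded quasisimple classical subgroup $L$ of dimension $d-O(1)$, modulo a unipotent subgroup normalized by $L$.

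Let $1\ne g\in L$ be semisimple with a fixed space of bounded codimension. Then $H$ contains at least $|g^L|\ge q^{-O(1)}|g^{T_i}|$ conjugates of $g$. So $g$ fixes a proportion $q^{-O(1)}$ of $P^{T_i}$, and hence of $P^T$. Thus $|\cP_g|\gtrsim v$, contrary to Lemma \ref{fix}(i).

\smallskip
Call a factor \emph{free} if none of its elements of prime order in $\pi_1\cup\pi_2$ fixes a point.

\smallskip\noindent\textbf{Step 2: if $i\ne j$ and $|T_i|\le|T_j|$, then $T_i$ is free.}
Otherwise some element of $T_i$ fixes a subquadrangle $\cQ'$ as in Lemma \ref{smallsub}, with $v'$ points and $b'$ lines, say. The other factors preserve $\cQ'$. So for a flag $(P,\ell)$ of $\cQ'$ we have $|P^{T_i}|\gtrsim v/v'\gtrsim st$ and $|\ell^{T_i}|\gtrsim b/b'$. In particular $|T_j|\gtrsim st$, while $\cQ'$ has only $O(st^{1/3})$ flags. Hence some $1\ne h\in T_j$ fixes $(P,\ell)$, and so fixes $P^{T_i}$ and $\ell^{T_i}$ elementwise. Lemma \ref{fix}(ii) gives
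\[
s^{3/2}t^{5/2}\lesssim \frac{vb}{v'b'}\lesssim s^3,
\]
so $a=1$. But then $|\cP_h|\gtrsim v/v'\gtrsim u^{10/3}$, contrary to Lemma \ref{fix}(i).

\smallskip\noindent\textbf{Step 3: $k=1$.}
Suppose that $k\ge2$. By Step 2 at most one factor is not free, and such a factor is normal in $G$. We claim that some nontrivial product $M$ of factors is normal in $G$ and has point orbits of length prime to $\pi_1\cup\pi_2$. If every free factor has order prime to $\pi_1\cup\pi_2$, take the product of the free factors.

Otherwise some free factor $T_j$ has an element $h$ of prime order in $\pi_i$, where $\{i,i'\}=\{1,2\}$. Let $M$ be the product of the other factors. No free factor in $M$ has an element $h'$ of prime order in $\pi_{i'}$, since $w(hh')$ would equal both $w_1$ and $w_2$. A factor which is not free preserves $\{P:P\sim P^h\}$, so the common length of its point orbits divides $w_i$. Hence the orbits of $M$ have length prime to $\pi_{i'}$. By \eqref{parts}, $T_j$ must then have an element of prime order in $\pi_{i'}$, and we may repeat the argument with $i$ and $i'$ exchanged. In particular, $T_j$ is the only free factor whose order is not prime to $\pi_1\cup\pi_2$. So $M$ is normal, and the claim holds.

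By \eqref{parts} and Lemma \ref{class}(ii), $|M|\lesssim s^{2/3}$. A long root element of a factor of $M$ has $O(|M|^{2/3})$ conjugates in $T$, and so $\lesssim s^{4/9}$ conjugates in $G$. This contradicts Lemma \ref{class}(i). Thus $T$ is simple. Its field is not negligible, since its rank is bounded and $|T|\gtrsim s^{1/2}$.
\end{proof}

\section{Sylow tori}

We may now fix the Lie type of $T$. Let $T$ be defined over $\mathbb F_q$, of characteristic $p$, and write $T=O^{p'}(\bG^F)$, where $\bG$ is a simple adjoint algebraic group and $F$ is a Steinberg endomorphism. Automorphisms of $T$ extend to $\bG$ and permute its $F$-stable closed subgroups \cite[\S2.5]{GLS}. Put $y=q$ and $\rho=1$, except for the Suzuki and Ree groups, where we write $q=py^2$ and put $\rho=p^{-1/2}$. Then
\[
|\bG^F|_{p'}=\prod_\Phi\Phi(y)^{m_\Phi},
\]
where $\Phi$ runs over a fixed finite set of irreducible integer polynomials. Each root of each $\Phi$ is $\rho$ times a root of unity. We assign each prime $r\ne p$ dividing $|T|$ to one $\Phi$ for which $\Phi(y)_r$ is largest, and say that $r$ \emph{belongs to} $\Phi$.

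Fix $\Phi$ and put $m=m_\Phi$. By Brou\'e and Malle \cite{BM}, $\bG$ has a Sylow $\Phi$-torus $\bS$. This is an $F$-stable torus with $|\bS^F|=\Phi(y)^m$, each proper $F$-stable subtorus of which has $\Phi(y)^j$ fixed points for some $j<m$. It is the only Sylow $\Phi$-torus in $C_\bG(\bS)$. Put $S=\bS\cap T$. Roots of $\bG$ are taken with respect to an $F$-stable maximal torus containing $\bS$. Thus, for $g\in S$, the group $C_\bG(g)^\circ$ is determined by the roots which are trivial on $g$.

There is a positive integer $C$, depending only on the type, with the following properties.
\begin{enumerate}[(T1)]
\item If $r$ belongs to $\Phi$, then $|T|_r$ divides $C|S|$. Otherwise $\Phi(y)_r$ divides $C$.
\item The common kernel in $\bS$ of any set of roots has component group of order dividing $C$.
\item If a root $\alpha$ is nontrivial on $\bS$, then $\Phi(y)$ divides $C|\alpha(S)|$.
\item $C$ is divisible by $|\bG^F:T|$ and by every positive integer up to the number of roots.
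\end{enumerate}
Here (T1) holds because the numbers $\Phi(y)$ have bounded common divisors. For (T3), apply (T2) to the $F$-orbit of $\alpha$. Since $T$ is normal in $G$, the order $|T_P|$ does not depend on the point $P$.

\subsection{Three lemmas}

\begin{lem}\label{derange}
Let $\tau$ be a set of primes and let $S'\le S$. If $|S'|_\tau/|T_P|_\tau$ is unbounded, then there is $r\in\tau$ such that at least half of the elements of $S'_r$ fix no point.
\end{lem}

\begin{proof}
The inner-diagonal automorphisms and the standard Frobenius map generate a subgroup of bounded index in $\Aut(T)$. The Frobenius map takes a semisimple element $g$ to a $\bG$-conjugate of $g^p$, and fusion in a maximal torus is controlled by the Weyl group. So a cyclic subgroup of $T$ has at most $\nu$ conjugates under $G$ inside $S$, where $\nu$ is bounded. Hence at most $\nu|T_P|_r$ elements of $S_r$ fix a point. By hypothesis, $|S'|_r>2\nu|T_P|_r$ for some $r\in\tau$.
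\end{proof}

\begin{lem}\label{orbit}
Let $g\in S$ be an $r$-element and $e$ a positive integer such that $\bM:=C_\bG(g)^\circ=C_\bG(g^e)^\circ$. Put $M=\bM\cap T$ and $N=N_G(\bM)$. Let $\omega$ be a point or line fixed by $g$. Suppose that $T_\omega$ has a Sylow $r$-subgroup $R$ in which all $e$-th powers centralize $\bM$. Then the elements of $\omega^G$ fixed by $g$ lie in $\omega^N$, and they form a negligible number of $M$-orbits of equal length.
\end{lem}

\begin{proof}
Suppose that $g$ fixes $\omega^\gamma$. Adjusting $\gamma$ by an element of $T_\omega$, we may assume that $\gamma g\gamma^{-1}\in R$. Then $\bM\le C_\bG(\gamma g^e\gamma^{-1})^\circ=\gamma\bM\gamma^{-1}$, so $\gamma\in N$. The group $M$ is normal in $N$. As $\bM$ has maximal rank, $|N:M|=O(|G:T|)$.
\end{proof}

The commuting argument in the next proof is familiar from the study of abelian point-regular groups \cite{DT}.

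\begin{lem}\label{line}
Let $g\in G$, and let $M\le C_G(g)$ have a negligible number of orbits on $\cP_g$, all of equal length. Let $H\le Z(M)$ have odd order and bounded rank, and suppose that the length of its shortest orbit on $\cP_g$ is not negligible. Suppose that for at least half of the elements $h\in H$ there is $P\in\cP_g$ with $P\sim P^h$. Then $|H:H_\ell|$ is negligible for some flag $(P,\ell)$ of $\cQ_g$.
\end{lem}

\begin{proof}
There is an $M$-orbit $\cO\subseteq\cP_g$ such that $\gtrsim|H|$ elements $h\in H$ satisfy $P\sim P^h$ for one, and hence every, $P\in\cO$. Fix $P\in\cO$ and put $\lambda=|P^H|$. Then $P$ has $\delta\gtrsim\lambda$ neighbours in $P^H$.

Call a line $\ell$ on $P$ \emph{long} if $\lambda_\ell:=|\ell\cap P^H|\ge3$. If $P$, $P^h$ and $P^{h'}$ are distinct points of $\ell$, then $P^{hh'}$ is collinear with the last two. So it lies on $\ell$, and $\ell^h=\ell$. Thus $H_\ell$ is transitive on $\ell\cap P^H$ when $\ell$ is long. A point off $\ell$ has just one neighbour on $\ell$, and so $\lambda_\ell(\delta-\lambda_\ell+1)\le\lambda$. If $\lambda_\ell\ge\delta/2$ for some long line, then we are done.

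Otherwise every long line has $\lambda_\ell\le2\lambda/\delta$, which is negligible. Since $H$ has bounded rank, $H/H_P$ has a negligible number of elements of order at most $2\lambda/\delta$. Hence $\gtrsim\lambda$ lines on $P$ contain exactly one further point $P^h$ of $P^H$. Such a line is not fixed by $h$, because $h$ has odd order. By Lemma \ref{two}(i), it meets $\cO$ in exactly two points.

Every point of $\cO$ therefore lies on $\gtrsim\lambda$ lines of $\cQ_g$ which meet $\cO$ in exactly two points. So $\cQ_g$ is a dual grid or a thick subquadrangle. An element of odd order preserves the two parts of a dual grid, and so moves none of its points to a neighbour. Thus $\cQ_g$ is thick, of order $(s',t')$ say, and $s'$ is not negligible. Since $|\cO|\approx|\cP_g|$, inequality \eqref{mixing} in $\cQ_g$ gives $\lambda s'^2\lesssim s'+t'\le2s'^2$, a contradiction.
\end{proof}

\subsection{The primes belonging to one torus}

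Let $i\in\{1,2\}$, and let $\tau$ be the set of primes in $\pi_i$ which belong to $\Phi$. We call $\Phi$ \emph{active for $\pi_i$} if $v_\tau$ is not negligible. Note that $v_\tau\approx|S|_\tau/|T_P|_\tau$. Let $\pi_*$ be the set of primes dividing $n-1$. It contains the primes dividing $u(u-1)$, and the primes outside $\pi_0$ which divide $t+1$.

\begin{prop}\label{nomix}
Suppose that $\Phi$ is active for $\pi_i$. Then $\Phi(y)\approx\Phi(y)_\tau$ if $i=1$, and $\Phi(y)\approx\Phi(y)_{\tau\cup\pi_*}$ if $i=2$.
\end{prop}

\begin{proof}
Put $\kappa=8C|G:T|a(a+1)(2a+1)$, a negligible integer. Let $r\notin\pi_i$ belong to $\Phi$, and assume that $r\notin\pi_*$ if $i=2$. By (T1) it suffices to prove that $\Phi(y)_r$ divides $C^3\kappa$. Suppose that, for each term of our sequence, this fails for some such $r$.

Put $H=S_\tau$. By Lemmas \ref{derange} and \ref{pure}(i), at least half of the elements $h\in H$ fix no point and have $w(h)=w_i$. For each such $h$, the group $S_r$ permutes the flags counted by $w(h)$. So it has an orbit on them whose length divides $(w_i)_r$.

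We claim that $(w_i)_r$ divides $\kappa$. If $r$ divides $w_i$, then $r\in\pi_0$. By (T1), the $S_r$-orbits on points and on lines have length at least $v_r/(C|G:T|)_r$ and $b_r/(2C|G:T|)_r$, respectively. The number of flags is $w_1w_2$, and it divides $2\operatorname{lcm}(v,b)$. Hence $(w_1w_2/w_i)_r$ divides $4C|G:T|$, and therefore so does $(u+1)_r$. The claim follows from the remarks before \eqref{parts}.

Let $\alpha$ be a root which is nontrivial on $\bS$. By (T3), the proportion of $g_0\in S_r$ with $\alpha(g_0^{C\kappa})=1$ is at most $1/(rC_r)$. By (T4), some $g_0$ has $\alpha(g_0^{C\kappa})\ne1$ for all such $\alpha$. Put $g=g_0^\kappa$. Then
\[
\bM:=C_\bG(g)^\circ=C_\bG(g^C)^\circ=C_\bG(\bS).
\]
By the claim, for each $h$ as above, $g$ fixes a point $P$ with $P\sim P^h$.

Let $R$ be any $r$-subgroup of $T$ containing $g$. By (T1), its $C$-th powers lie in one $T$-conjugate of $\bS$. This conjugate centralizes $g^C$, so it is $\bS$ itself. Thus Lemma \ref{orbit} applies, with $e=C$, to every point and line fixed by $g$. The group $N$ normalizes $H$. Lemma \ref{line} now gives a flag $(P,\ell)$ of $\cQ_g$ with $|H:H_\ell|$ negligible.

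If $i=1$, then $|H_\ell|\le|T_P|_\tau$ by Lemma \ref{pure}(iii). This is impossible, because $\Phi$ is active. So let $i=2$. Every line of $\ell^G$ fixed by $g$ lies in $\ell^N$, so its stabilizer in $H$ has negligible index. If two such lines passed through $P$, then $|H:H_P|$ would be negligible, which is false. So $g$ fixes exactly one of the lines of $\ell^G$ on $P$, and their number is $1$ modulo $r$. This number is $t+1$, or it is $(u+1)/2$ with $a=1$. Hence $r$ divides $u(u-1)$, contrary to $r\notin\pi_*$.
\end{proof}

\begin{prop}\label{exponent}
Suppose that $\Phi$ is active for $\pi_i$. Then there is an integer $k$, with $1\le k\le m$, such that $v_\tau\approx\Phi(y)_\tau^k$ and $\Phi(y)_\tau^k$ divides a bounded multiple of $v$.
\end{prop}

\begin{proof}
Let $r\in\tau$. Choose a point $P$ and a Sylow $r$-subgroup $R$ of $T_P$ such that $R_0=R\cap S$ has index dividing $C$ in $R$. We define a set $\Delta_r$ of roots, an element $g_r\in R_0$ and an integer $e$ as follows.

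If $r\nmid C$, then $R=R_0$. Let $\Delta_r$ consist of the roots trivial on $R$, and put $e=1$. By (T4) there is $g_r\in R$ on which all other roots are nontrivial.

For each of the finitely many $r$ dividing $C$, we may assume that each $|\alpha(R_0)|$ is either constant or tends to infinity. Let $\Delta_r$ consist of the roots $\alpha$ of the first kind. Choose a bounded $e$ such that all $e$-th powers in $R$ lie in $R_0$ and in the kernel of every root in $\Delta_r$. By counting, there is $g_0\in R_0$ such that the order of $\alpha(g_0)$ tends to infinity for all $\alpha\notin\Delta_r$. Put $g_r=g_0^e$.

In both cases, the roots trivial on $g_r$ and those trivial on $g_r^e$ are exactly the members of $\Delta_r$. So Lemma \ref{orbit} applies to $g_r$ and $P$. Let $\bS_r$ be the identity component of $\bS\cap Z(C_\bG(g_r)^\circ)$, and write $|\bS_r^F|=\Phi(y)^{j_r}$. Let $j$ be the largest $j_r$, and fix $r$ with $j_r=j$. By (T2), and because each $R$ has bounded rank, $|T_P|_\tau$ divides a bounded multiple of $\Phi(y)^j$. It remains to show that $|T_P|_\tau\gtrsim\Phi(y)_\tau^j$, for then $k=m-j$ will do.

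Suppose not. Then $j>0$, so $g:=g_r\ne1$. Put $S'=\bS_r\cap T$, a central subgroup of the group $M$ of Lemma \ref{orbit}. By Lemma \ref{derange}, for some $r'\in\tau$ there is an $r'$-element $h\in S'$ fixing no point. By Lemma \ref{pure}(ii), $\cQ_g$ is a thick subquadrangle, of order $(s',t')$ and with character $\chi'$, say.

We have $\chi'(h)\in\{0,-1\}$. If $r'=r$, this is Lemma \ref{brauer}(i) applied in $\cQ_g$. If $r'\ne r$, then $\chi'(h)=\chi(gh)$ by Lemma \ref{brauer}(ii) for $r$, and we apply Lemma \ref{brauer}(i) for $r'$. So $h$ moves exactly $s't'+1$ or $(s'+1)(t'+1)$ points of $\cQ_g$ to neighbours. These points form a union of $M$-orbits, and each $M$-orbit on $\cP_g$ has length $\gtrsim(s'+1)(s't'+1)$. Hence $s'$ is negligible, and so is $|\cP_g|$. Then $|S':S'_P|$ is negligible, contrary to our supposition.
\end{proof}

\section{The parameters and the quadrangle}

\subsection{Polynomials with small coefficients}

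Call a rational number \emph{small} if its numerator and denominator are negligible. Call a polynomial \emph{small} if it has bounded degree and small rational coefficients. Sums, products, compositions, monic factors, resultants and B\'ezout coefficients of small polynomials are small. Since $y$ is not negligible, we have two principles.
\begin{enumerate}[(P1)]
\item A small polynomial which vanishes at $y$ is zero.
\item If two small polynomials are coprime, then the numerators of their values at $y$ have negligible greatest common divisor.
\end{enumerate}
Call a nonzero small polynomial \emph{circular} if each of its nonzero roots is $\rho$ times a root of unity.

Suppose that $y=cy_1^k$, where $c$ and $y_1$ are powers of $p$, $c$ is small and $k$ is bounded. By \emph{rescaling} we mean replacing $y$ by $y_1$, $\rho$ by $(\rho/c)^{1/k}$, and each polynomial $f(x)$ which is evaluated at $y$ by $f(cx^k)$. This preserves circularity and the squarefreeness of each $\Phi$, and $y/\rho$ remains a rational power of $p$.

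\begin{lem}\label{dirichlet}
Let $z\le v$ be a power of $p$, and let $f$ and $R$ be small polynomials with $R(0)\ne0$. Suppose that the numerator of $R(zf(y))$ and some $\Phi(y)$ have a common divisor $D$ which is not negligible. Then, after rescaling, $z$ is a small multiple of a bounded power of $y$.
\end{lem}

\begin{proof}
The polynomial $R_1(X)=\prod_{\Phi(\xi)=0}R(Xf(\xi))$ is small and nonzero. After removing a negligible factor, $D$ divides the numerator of $R_1(z)$. Also $q^d\equiv1\pmod D$ for some bounded $d$.

Let $K$ be a constant. By Dirichlet's approximation theorem there are integers $1\le i\le K$ and $j\ge0$ such that $\theta=z^iq^{-dj}$ satisfies $|\log\theta|\le(d/K)\log q$. Since $z^i\equiv\theta\pmod D$, the numerator of the resultant of $R_1(X)$ and $X^i-\theta$ is divisible by $D$, up to a negligible factor. This numerator is $\lesssim q^{d\deg R_1/K}$, so it is zero if $K$ is large enough. Thus $\theta$ is the $i$-th power of a root of $R_1$, and hence is small.

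So $z^i$ is a small multiple of a bounded power of $y$. If $\log_py$ is bounded, rescale with $y_1=p$. Otherwise $p$ is negligible, and we take $y_1$ to be the largest power of $p$ with $y_1^i\le y$.
\end{proof}

\begin{lem}\label{circle}
Let $h$ be a real polynomial of degree $k\ge1$, and let $\zeta\in\mathbb C\setminus\mathbb R$. If every nonzero root of $h-\zeta$ has modulus $\rho$, then $h=\lambda x^k+\mu$ with $|\lambda|\rho^k=|\zeta-\mu|$.
\end{lem}

\begin{proof}
Note that $h(0)\ne\zeta$. We may take $\rho=1$. The roots of $h-\bar\zeta$ are then the inverses of those of $h-\zeta$, so $x^k(h(1/x)-\bar\zeta)=\eta(h(x)-\zeta)$ for a constant $\eta$. Subtracting the complex conjugate identity shows that $(\zeta-\bar\zeta)x^k-(\eta-\bar\eta)h(x)$ is constant.
\end{proof}

\begin{prop}\label{power}
We may assume that $a$ is constant, and that $u=q^k$ for a constant integer $k$.
\end{prop}

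\begin{proof}
We may assume that either $a$ is constant, or $a\to\infty$ and so $u$ is negligible. Put $R=\Psi_{a+1}$ in the first case and $R=ux-1$ in the second. The number $un-1=(s^2-1)/(u+1)$ is divisible by $\Psi_{a+1}(u)$, and $\Psi_{a+1}$ is self-reciprocal. So in both cases $\Psi_{a+1}(u)$, and hence $v_{\pi_2}$, divides $R(n)$.

Moreover, $R(n)_{\pi_*}$ is negligible. Indeed, any prime in $\pi_*$ which divides $R(n)$ divides $R(1)$. In the first case $R(1)\le2$ and $4\nmid R(n)$. In the second case such a prime $r$ divides $u-1$, and $(s^2-1)_r$ divides $(a+1)(u^2-1)$.

For $i=1,2$, put $z_i=v_p$ if $p\in\pi_i$, and $z_i=1$ otherwise. By \eqref{parts} and Propositions \ref{nomix} and \ref{exponent}, $n=z_1f(y)$ with $f$ circular. If $p\in\pi_1$, then some $\Phi$ is active for $\pi_2$, and Lemma \ref{dirichlet} allows us to rescale and absorb $z_1$ into $f$. So we may assume that
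\[
n=f(y).
\]
Let $\Phi$ be active for $\pi_2$, and write $\Phi=\Phi'\Phi''$, where $\Phi'=\gcd(\Phi,R\circ f)$. As $\Phi(y)_\tau$ divides a bounded multiple of $R(n)$, the $\tau$-part of $\Phi''(y)$ is small by (P2). The $\pi_*$-part of $\Phi'(y)$ is also small. By Proposition \ref{nomix}, $\Phi(y)_\tau$ is therefore a small multiple of $\Phi'(y)$. Proposition \ref{exponent} now gives a circular polynomial $g$ with
\[
\Psi_{a+1}(u)=z_2g(y).
\]

\smallskip\noindent\textbf{Case 1: $a$ is constant.}
Here $R$ has no real root, so $R(f(0))\ne0$. As $z_2$ divides $R(f(y))$, it is negligible by (P2), and we absorb it into $g$. Then $uf(y)\equiv1\pmod{g(y)}$, so $f$ and $g$ are coprime. Let $h$ be the small polynomial with $hf\equiv1\pmod g$ and $\deg h<\deg g$. For some negligible positive integer $D$ we have $Du\equiv Dh(y)\pmod{g(y)}$. Both sides are $o(g(y))$, because $\deg\Psi_{a+1}\ge2$. Hence $u=h(y)$. By (P1),
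\[
g=\Psi_{a+1}\circ h\quad\text{and}\quad f=\Psi_{2a+1}\circ h.
\]
By Lemma \ref{circle}, $h=\lambda x^k+\mu$, and $|\zeta-\mu|=|\lambda|\rho^k$ for every root $\zeta$ of $\Psi_{a+1}\Psi_{2a+1}$. There are at least four distinct such roots, all on the unit circle. So $\mu=0$ and $u=(y/\rho)^k$. In particular $p$ divides $u$, so $p\notin\pi_1$ and no rescaling took place. Thus $y/\rho=q$, or else $q$ is an odd power of $p$ and $y/\rho=\sqrt q$. In either case the integer $u$ is a bounded power of $q$.

\smallskip\noindent\textbf{Case 2: $a\to\infty$.}
Here $s+1$ is a small multiple of $z_2g(y)$, and $s^2+u=u(u+1)n$. If $p\in\pi_2$, then some $\Phi$ is active for $\pi_1$, and Lemma \ref{dirichlet}, applied with the polynomial $(x-1)^2+u$, allows us to absorb $z_2$. So $s=h(y)$, where $h+1$ and $h^2+u$ are circular. By Lemma \ref{circle}, $h=\lambda x^k+\mu$ with $\lambda^2\rho^{2k}=\mu^2+u$.

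Since $h+1$ is circular, either $\mu=-1$, or $(\mu+1)^2=\mu^2+u$ and $\mu=(u-1)/2$. Since $h^2+u$ is circular, $(\sqrt{-u}-\mu)^2/(\mu^2+u)$ is a root of unity. Its real part is rational, so $\mu^2/u\in\{0,\frac13,1,3\}$. Hence $u=3$ and $\mu=\pm1$. Thus $s=2z+\mu$, where $z=(y/\rho)^k$ is a power of $p$.

If $\mu=1$, then $3(t+1)=h(y)+3$. The polynomial $h+3$ is coprime to $x$ and to every $\Phi$. By (P2), this contradicts the fact that $t+1$ divides $|G|$.

If $\mu=-1$, then $3^{a+1}+1=2z$. Here $a+1$ is even, for otherwise $z\equiv2\pmod4$. Modulo $3$ we see that $z$ is not a square. By St\o rmer \cite{St}, $X^2+1=2Y^j$ has no solution with $X>1$ and $j>1$ odd. So $z=p$, whence $p\in\pi_2$, $v_p=p$ and $t<p$. As $n=(p^2-p+1)/3$ divides $|G|$, we have $T\ne\PSL_2(p)$. So $p^2$ divides $|T|$, and some element of order $p$ fixes a point. By Lemma \ref{pure}(ii), it fixes a proper subquadrangle with $s'\ge p-1$ and $t'=t$. This contradicts Lemma \ref{basics}(iv), so Case 2 does not occur.
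\end{proof}

\subsection{Identifying the quadrangle}

\begin{proof}[Proof of Theorem \ref{main}]
Take a sequence of counterexamples satisfying Hypothesis \ref{hyp}. By Proposition \ref{power}, $v=V(q)$ for the fixed polynomial
\[
V(x)=(x^{k(a+1)}+1)(x^{k(2a+1)}+1).
\]
Hence $T_P$ contains a Sylow $p$-subgroup of $T$. By Tits' lemma \cite[(1.6)]{Se}, a proper subgroup with this property lies in a proper parabolic subgroup. Applying this to $T$ and to the simple factors of its Levi subgroups, we find a parabolic subgroup $K$ with $O^{p'}(K)\le T_P\le K$. So $|K:T_P|$ divides the order of a Cartan subgroup, and hence divides a bounded power of $(q^2-1)(q^3-1)$.

By the Bruhat decomposition, $|T:K|=\Pi(q)$, where $\Pi$ is a monic polynomial with non-negative integer coefficients and $\Pi(0)=1$. We may take $\Pi$ to be fixed. As $\Pi(q)$ divides $V(q)$ for infinitely many $q$, the polynomial $\Pi$ divides $V$. The number $V(q)/\Pi(q)$ divides $|G:T||K:T_P|$, and $V$ does not vanish at a cube root of unity. So $V=(x+1)^j\Pi$ for some $j$, by (P2). The coefficient of $x$ in $V$ is zero, and hence $j=0$.

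Thus $T$ is transitive on $\cP$ and $T_P=K$. The Weyl group of the $BN$-pair of $T$ has a parabolic subgroup of index $\Pi(1)=4$, so it has type $A_3$ or $B_2$. The possibilities are as follows.
\[
\begin{array}{l|l}
T&\Pi\\\hline
\PSL_4(q),\ \PSp_4(q)&(x+1)(x^2+1)\\
\PSU_4(q)&(x+1)(x^3+1),\quad(x^2+1)(x^3+1)\\
\PSU_5(q)&(x^2+1)(x^5+1),\quad(x^3+1)(x^5+1)
\end{array}
\]
Comparison with $V$ gives $k=1$ and leaves two cases. Either $a=1$ and $T=\PSU_4(q)$ acts as on the points of $\herm(3,q^2)$, or $a=2$ and $T=\PSU_5(q)$ acts as on the lines of $\herm(4,q^2)$. Both actions have rank $3$, with subdegrees $1$, $s(t+1)$ and $s^2t$. So $\cQ$ has the same collinearity graph as the corresponding classical quadrangle. The lines are the maximal cliques of this graph, and hence the two quadrangles are isomorphic. Thus $(\cQ,G)$ is not a counterexample, and the theorem is proved.
\end{proof}

\section{Concluding remarks}

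Some restriction on size is needed for the conclusion about $G$, because $\PSL_3(4)$ is transitive on the points of $\herm(3,9)$. We know of no exception to the conclusion about $\cQ$.

The main obstacle to other orders is the set of primes dividing both $s+t$ and $v$, about which Lemma \ref{brauer} says nothing. For our orders their contribution is controlled by \eqref{parts}. For a quadrangle of order $(q-1,q+1)$, by contrast, every prime dividing $v$ is of this kind, and the two non-classical quadrangles in Kantor's conjecture have such orders. We also leave open whether transitivity on lines can be omitted from Theorem \ref{main}(b).

\begin{thebibliography}{99}

\bibitem{BGMRS} J. Bamberg, M. Giudici, J. Morris, G. F. Royle and P. Spiga, Generalised quadrangles with a group of automorphisms acting primitively on points and lines, \emph{J. Combin. Theory Ser. A} 119 (2012).

\bibitem{BLS1} J. Bamberg, C. H. Li and E. Swartz, A classification of finite antiflag-transitive generalized quadrangles, \emph{Trans. Amer. Math. Soc.} 370 (2018).

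\bibitem{BLS2} J. Bamberg, C. H. Li and E. Swartz, A classification of finite locally 2-transitive generalized quadrangles, \emph{Trans. Amer. Math. Soc.} 374 (2021).

\bibitem{BPP} J. Bamberg, T. Popiel and C. E. Praeger, Simple groups, product actions, and generalized quadrangles, \emph{Nagoya Math. J.} 234 (2019).

\bibitem{Ben} C. T. Benson, On the structure of generalized quadrangles, \emph{J. Algebra} 15 (1970).

\bibitem{Br} M. Brou\'e, On Scott modules and $p$-permutation modules: an approach through the Brauer morphism, \emph{Proc. Amer. Math. Soc.} 93 (1985).

\bibitem{BM} M. Brou\'e and G. Malle, Th\'eor\`emes de Sylow g\'en\'eriques pour les groupes r\'eductifs sur les corps finis, \emph{Math. Ann.} 292 (1992).

\bibitem{BVM} F. Buekenhout and H. Van Maldeghem, Finite distance-transitive generalized polygons, \emph{Geom. Dedicata} 52 (1994).

\bibitem{BFL} T. C. Burness, T. Feng and J. Lu, Primitive flag-transitive generalized quadrangles, arXiv:2610.38819.

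\bibitem{CGS} P. J. Cameron, J.-M. Goethals and J. J. Seidel, Strongly regular graphs having strongly regular subconstituents, \emph{J. Algebra} 55 (1978).

\bibitem{DT} S. De Winter and K. Thas, Generalized quadrangles with an abelian Singer group, \emph{Des. Codes Cryptogr.} 39 (2006).

\bibitem{FS} P. Fong and G. M. Seitz, Groups with a $(B,N)$-pair of rank 2, I and II, \emph{Invent. Math.} 21 (1973) and 24 (1974).

\bibitem{GLS} D. Gorenstein, R. Lyons and R. Solomon, \emph{The Classification of the Finite Simple Groups, Number 3}, Amer. Math. Soc., 1998.

\bibitem{K} W. M. Kantor, Automorphism groups of some generalized quadrangles, in \emph{Advances in Finite Geometries and Designs}, Oxford Univ. Press, 1991.

\bibitem{KL} P. Kleidman and M. Liebeck, \emph{The Subgroup Structure of the Finite Classical Groups}, Cambridge Univ. Press, 1990.

\bibitem{NS} S. R. Nelson and E. Swartz, Character theoretic techniques for nonabelian partial difference sets, arXiv:2507.23039.

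\bibitem{PT} S. E. Payne and J. A. Thas, \emph{Finite Generalized Quadrangles}, 2nd ed., European Math. Soc., 2009.

\bibitem{Sc} L. L. Scott, Modular permutation representations, \emph{Trans. Amer. Math. Soc.} 175 (1973).

\bibitem{Se} G. M. Seitz, Flag-transitive subgroups of Chevalley groups, \emph{Ann. of Math.} 97 (1973).

\bibitem{St} C. St\o rmer, Solution compl\`ete en nombres entiers de l'\'equation $m\arctan\frac1x+n\arctan\frac1y=k\frac\pi4$, \emph{Bull. Soc. Math. France} 27 (1899).

\bibitem{Sw} E. Swartz, On generalized quadrangles with a point regular group of automorphisms, arXiv:1710.09019.

\bibitem{T} J. A. Thas, Interesting pointsets in generalized quadrangles and partial geometries, \emph{Linear Algebra Appl.} 114/115 (1989).

\bibitem{Y} S. Yoshiara, A generalized quadrangle with an automorphism group acting regularly on the points, \emph{European J. Combin.} 28 (2007).

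\end{thebibliography}

\end{document}
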